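\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Det}{\det R\Gamma}

\begin{document}

\title{Pluricanonical forms on $M_{g,n}$ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The coarse moduli space $M_{g,n}$ of $n$-pointed curves of genus $g$ is
shown to be of general type over every algebraically closed field when
$g\ge 3$ and $n\ge 11g+12$. The bound does not depend on the
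characteristic. The regularity of pluricanonical forms is tested on regular
models of the generic curve, so that wild quotient singularities need not be
analyzed.
\end{abstract}

\maketitle

\section{Introduction}

Let $M_{g,n}$ be the coarse moduli space of smooth $n$-pointed curves of
genus $g$ over an algebraically closed field $k$. In characteristic zero,
$M_g$ is of general type for $g\ge 22$ \cite{HM} \cite{EH} \cite{FJP}, and
$M_{g,n}$ is of general type for $g\ge 3$ and $n$ large \cite{CHM}
\cite{Lo}. These results are obtained in two stages. One constructs
pluricanonical forms on the stack of stable curves, and then shows that they
acquire no poles on a resolution of the coarse space.

The first stage passes to characteristic $p$ by semicontinuity. The second
does not. It rests on the Reid--Tai criterion or on similar facts about tame
quotients, whereas even a linear quotient by $\mathbb{Z}/p$ can fail to be
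log canonical \cite{Ya}. Marking more points does not remove the difficulty,
since a component without marked points keeps its automorphisms. In
characteristic two, for instance, every elliptic tail contributes a wild one.

We prove here that $M_{g,n}$ is of general type in every characteristic if
\[
   g\ge 3, \qquad n\ge 11g+12 .
\]
In particular these spaces are neither separably uniruled nor stably
rational. We know of no published result of this kind that allows all
primes. Our range falls short of the one known in characteristic zero:
nothing is proved below for $n\le 11g+11$, and in particular nothing for
$M_g$ itself.

The forms are produced in three steps.

\textbf{First step:} For every divisorial valuation of the function field of
$M_{g,n}$, give a sufficient condition for a pluricanonical form to be
regular, in terms of the minimal regular model of the generic curve
(Proposition~\ref{P:criterion}). The valuation ring is not extended, so no
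group action appears.

\textbf{Second step:} Use the Chow form of the canonical curve to construct
a tensor that is integral on all of these models
(Proposition~\ref{P:chow}).

\textbf{Third step:} Use the marked points to construct further integral
tensors, enough to separate general pointed curves
(Proposition~\ref{P:det}).

The second step is a local form of the slope inequality of Cornalba--Harris
and Xiao \cite{CH} \cite{Xi}, in the spirit of Bost \cite{Bo}. The third
uses the determinants whose divisors were studied by Logan \cite{Lo}. The
closest antecedent of the first step is Sernesi's work \cite{Se}, which
bounds deformations of a complex fibered surface by Riemann--Roch on the
surface. The new point is an estimate for the torsion of the relative
differentials along a wild fiber over an imperfect residue field
(Lemma~\ref{L:torsion}).

After fixing notation we treat the second and third steps, which are short,
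and then the first. The appendix proves the form of Noether's formula that
we need.

\section{Generalities on regular models}

Fix $g\ge 3$ and $n\ge 11g+12$. Put $N=3g-3+n$, $K=k(M_{g,n})$ and
$\omega_K=\bigwedge^N\Omega_{K/k}$. A \emph{divisorial valuation ring} of
$K$ is the local ring $R$ of a prime divisor on a normal variety with
function field $K$. Since $k$ is perfect, $\Omega_R:=\Omega_{R/k}$ is free
of rank $N$. Thus $\omega_R=\bigwedge^N\Omega_R$ is a lattice in $\omega_K$.

A form $s\in\omega_K^{\otimes q}$ is \emph{regular} if it lies in
$\omega_R^{\otimes q}$ for every such $R$. We say that $M_{g,n}$ is of
\emph{general type} if, for some $q$, the field $K$ is finite over the field
generated by the ratios of regular $q$-canonical forms. This definition
needs no resolution of singularities. It is the usual one when a smooth
projective model exists.

A general pointed curve has no automorphisms, so there is a generic pointed
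curve $(C,x_1,\dots,x_n)$ over $K$. The curve $C$ is not hyperelliptic. Put
$E=H^0(C,\omega_C)$ and consider the one-dimensional $K$-vector spaces
\[
  \lambda=\det E,\qquad \kappa=\langle\omega_C,\omega_C\rangle,\qquad
  L_i=x_i^*\omega_C,\qquad L=L_1\cdots L_n .
\]
Tensor products of lines are written multiplicatively, and
$\langle\ ,\ \rangle$ is Deligne's pairing \cite{De}. For every proper flat
family of Gorenstein curves there is a canonical isomorphism
\begin{equation}\label{E:deligne}
  \Det(\omega^2)\cong\langle\omega,\omega\rangle\otimes\Det(\omega),
\end{equation}
compatible with base change. The Kodaira--Spencer map identifies
$\Omega_{K/k}$ with $H^0(C,\omega_C^2(\sum x_i))$. Taking residues at the
$x_i$ and using \eqref{E:deligne}, we obtain
\begin{equation}\label{E:canonical}
   \omega_K=\kappa\,\lambda\,L .
\end{equation}
By Mumford's theorem \cite[Theorem 5.10]{Mu}, the line bundle
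$\lambda^{12}\kappa^{-1}$ on the stack of stable curves of genus $g$ has a
section whose divisor is the boundary. We denote this section, and its value
at $C$, by $\Delta$.

Now let $R$ be a divisorial valuation ring of $K$, with uniformizer $t$. Let
$\cX$ be the minimal regular model of the unpointed curve $C$ over $R$, and
let $\omega$ be its relative dualizing sheaf. For a coherent sheaf supported
on the special fiber, $h^i$ and $\chi$ refer to lengths over $R$. We use the
following facts, none of which requires a perfect residue field
\cite[Chapter 9]{Li}.
\begin{enumerate}
\item[(a)] For an effective vertical divisor $V$ one has
  $\omega\cdot V\ge 0$. For any vertical divisor $V$ one has $V^2\le 0$.
\item[(b)] For an effective vertical divisor $V$ and a line bundle $A$,
  \[ \chi(A|_V)=A\cdot V-\tfrac12\,(V^2+\omega\cdot V). \]
\item[(c)] Each $x_i$ extends to a section $\bar x_i$, contained in the
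  smooth locus of $\cX/R$. Different sections may meet.
\item[(d)] Because there is a section, $H^1(\cX,\cO)$ is torsion-free. By
  duality, $H^1(\cX,\omega)=R$.
\end{enumerate}

For a coherent sheaf $\cF$ on $\cX$, the determinant of cohomology
$\Det(\cF)$ is a lattice in $\Det(\cF|_C)$, and it is multiplicative in
exact sequences \cite{KM}. If $\cF$ is supported on the special fiber, then
\begin{equation}\label{E:vertical}
   \Det(\cF)=t^{-\chi(\cF)}R\subset K .
\end{equation}

Let $E_R=H^0(\cX,\omega)$, and let $W$ be the largest effective divisor on
which all elements of $E_R$ vanish. It is vertical. Put
\[
   H=\omega(-W),\qquad w=2\,\omega\cdot W-W^2\ \ge 0 .
\]
Thus $E_R$ is a module of sections of $H$ with finitely many common zeros.
We choose the lattices
\[
  \lambda_R=\det E_R,\qquad \kappa_R=\langle\omega,\omega\rangle,\qquad
  L_{i,R}=\bar x_i^*H
\]
in $\lambda,\kappa,L_i$. Note that the last one is defined with $H$ rather
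than $\omega$. By \eqref{E:deligne} and (d),
$\Det(\omega^2)=\kappa_R\lambda_R$. For an element $s$ of a product of
integral powers of these lines, $\ord_R s$ denotes its valuation relative to
the corresponding lattice. Finally put
\[
   \delta=\ord_R\Delta .
\]
Both $w$ and $\delta$ depend on $R$.

\section{Construction of forms: second step}

\begin{proposition}\label{P:chow}
There exist $m\ge1$ and a nonzero element
$\xi\in\kappa^{gm}\lambda^{-4(g-1)m}$ such that
\[
   \ord_R\xi\ \ge\ gm\,w
\]
for every divisorial valuation ring $R$ of $K$.
\end{proposition}

\begin{proof}
Put $d=2g-2$. For $\alpha,\beta\in E$ with $\alpha\neq0$, Deligne's symbol
$\Phi(\alpha,\beta)=\langle\alpha,\beta\rangle\in\kappa$ is the norm of
$\beta$ along the divisor of $\alpha$. Hence $\Phi$ is a polynomial of
bidegree $(d,d)$ on $E\times E$ with values in $\kappa$, namely the Chow
form of the canonical curve $C\subset\pp^{g-1}$.

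By Clifford's theorem, the moving part of any subseries of $|\omega_C|$ of
dimension $r\ge1$, over an algebraic closure of $K$, has degree at least
$2r$. Since $d=2(g-1)$, this says that the canonical curve is linearly
semistable. A linearly semistable curve is Chow semistable, in any
characteristic \cite[Theorem 4.12]{Mu}. So some homogeneous
$SL_g$-invariant polynomial $I$ of positive degree in the coefficients of a
form of bidegree $(d,d)$ does not vanish at $\Phi$. Formation of invariants
commutes with extension of the ground field, so we may take $I$ with
coefficients in $k$. Replacing it by a power, we may assume that its degree
is $gm$. Then $I$ is a semi-invariant of $GL_g$, and
\[
   \xi=I(\Phi)\in\kappa^{gm}\lambda^{-2dm}
\]
is independent of the choice of a basis of $E$.

Given $R$, choose a basis $\alpha_1,\dots,\alpha_g$ of $E_R$ and a generator
of $\kappa_R$. It suffices to show that the coefficients of $\Phi$ in these
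bases are divisible by $t^w$. Let $R'$ be the localization of
$R[u_1,\dots,u_g,v_1,\dots,v_g]$ at the prime ideal $(t)$. The surface
$\cX_{R'}$ is regular, and intersection numbers with vertical divisors are
unchanged by this base change. As sections of $\omega$, the elements
$\alpha=\sum u_j\alpha_j$ and $\beta=\sum v_j\alpha_j$ have divisors
$D_\alpha+W$ and $D_\beta+W$. Here $D_\alpha$ and $D_\beta$ are effective
and horizontal, belong to $|H|$, and have no common component. The valuation
of Deligne's symbol is the intersection number of the two divisors, so
\[
  \ord_{R'}\Phi(\alpha,\beta)
   =D_\alpha\cdot D_\beta+2H\cdot W+W^2
   \ \ge\ 2\,\omega\cdot W-W^2=w .
\]
The left side is the least valuation of a coefficient of $\Phi$.
\end{proof}

\section{Construction of forms: third step}

For a subset $S\subset\{1,\dots,n\}$ with $g$ elements, let
\[
   p_S\in\lambda^{-1}\prod_{i\in S}L_i
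\]
be the determinant of the evaluation map $E\to\bigoplus_{i\in S}L_i$. It is
nonzero, because the points are generic. Put $\mu=\binom{n-1}{g-1}$ and
\[
   P=\prod_S p_S\ \in\ \lambda^{-\mu n/g}L^{\mu}.
\]
For $a\le g<i$, write $p_{a,i}$ for $p_S$ with
$S=(\{1,\dots,g\}\setminus\{a\})\cup\{i\}$. Let $\mathcal R$ be the finite
set of rational functions
\[
   \frac{p_{a,i}\,p_{b,j}}{p_{a,j}\,p_{b,i}}\in K,
   \qquad a,b\le g<i,j,\quad a\ne b,\quad i\ne j .
\]

\begin{proposition}\label{P:det}
For every divisorial valuation ring $R$ and every $r\in\mathcal R$,
\[
   \ord_R P\ge0,\qquad \ord_R(rP)\ge0 .
\]
Moreover $K$ is a finite extension of $k(\mathcal R)$.
\end{proposition}

\begin{proof}
Evaluation maps $E_R$ into $\bar x_i^*H=L_{i,R}$, so $\ord_R p_S\ge0$. Both
$P$ and $rP$ are products of the $p_S$. This proves the first assertion.

Consider the dense open subset of $M_{g,n}$ where the curve is not
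hyperelliptic and no $p_S$ vanishes. Choose coordinates on the canonical
space $\pp^{g-1}$ in which $x_1,\dots,x_g$ are the coordinate points and
$x_{g+1}=(1:\dots:1)$. The functions in $\mathcal R$ with $j=g+1$ are then
the ratios of the coordinates of the remaining points. So if $\mathcal R$
takes the same values at two pointed curves of this open set, their
canonical models $C_1,C_2\subset\pp^{g-1}$ have the same $n$ marked points.

A canonical curve is an intersection of hypersurfaces of degree at most
four. Indeed it is a plane quartic if $g=3$, and its ideal is generated by
quadrics and cubics if $g\ge4$ \cite{SD}. As $n>4(2g-2)$, every
hypersurface of degree at most four containing $C_1$ contains $C_2$. Hence
$C_1=C_2$. The functions in $\mathcal R$ therefore define an injective map
on a dense open subset, and $k(\mathcal R)$ has transcendence degree $N$.
\end{proof}

\section{Construction of forms: first step}

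\begin{proposition}\label{P:criterion}
Let $R$ be a divisorial valuation ring of $K$. Then $\delta\ge0$. If
$s\in(\kappa\lambda L)^q=\omega_K^{\otimes q}$ satisfies
\[
   \ord_R s\ \ge\ q\,(2\delta+w),
\]
then $s\in\omega_R^{\otimes q}$.
\end{proposition}

The proof occupies most of this section. Write $\Omega=\Omega_{\cX/R}$. The
scheme $\cX$ is regular and essentially of finite type over the perfect
field $k$, so $\Omega_{\cX/k}$ is locally free of rank $N+1$. The sequence
\begin{equation}\label{E:cotangent}
  0\to\Omega_R\otimes\cO\to\Omega_{\cX/k}\to\Omega\to0
\end{equation}
is exact on the left because $C$ is smooth. The canonical map
$\Omega\to\omega$ is an isomorphism on the smooth locus of $\cX/R$. Define
$\cT$ and $\cQ$ by the exact sequence
\begin{equation}\label{E:TQ}
   0\to\cT\to\Omega\to\omega\to\cQ\to0 .
\end{equation}
Both are supported on the special fiber, away from the sections $\bar x_i$.
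The sheaf $\cT$ is the torsion subsheaf of $\Omega$. We have
$\cQ=\omega/J\omega$, where $J$ is the ideal of maximal minors of the first
map in \eqref{E:cotangent}.

Let $Z$ be the divisorial part of the subscheme defined by $J$. Taking
elementary divisors at the generic point of each component of the fiber, we
see that $\cT$ and $\cQ$ both have one-dimensional cycle $Z$. Consequently
the number
\[
   e=\chi(\cQ)-\chi(\cT)
\]
does not change when $\cT$ and $\cQ$ are twisted by the same line bundle.
Noether's formula, proved in the appendix, states that
\begin{equation}\label{E:noether}
   e=\delta .
\end{equation}

\begin{lemma}\label{L:torsion}
One has
\[
  \delta\ \ge\ \omega\cdot Z-\tfrac12Z^2\ \ge\ 0,
  \qquad\quad
  h^0(\cT\otimes H)\ \le\ \delta-\tfrac12W^2 .
\]
\end{lemma}

\begin{proof}
Let $\cS$ be the kernel of $\Omega_{\cX/k}\to\omega$. It is reflexive, hence
locally free of rank $N$, and there is an exact sequence
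\begin{equation}\label{E:S}
   0\to\Omega_R\otimes\cO\to\cS\to\cT\to0 .
\end{equation}
Thus $\cT$ has projective dimension at most one. In particular it has no
nonzero subsheaf of finite length.

Choose a full flag of direct summands
$0=F_0\subset F_1\subset\dots\subset F_N=\Omega_R$, and let $\cS_j$ be the
saturation of $F_j\otimes\cO$ in $\cS$. Then $\cS_j/\cS_{j-1}$ is
torsion-free of rank one, contains $(F_j/F_{j-1})\otimes\cO\cong\cO$, and
agrees with it on $C$. So it is a subsheaf of finite colength of
$\cO(Z_j)$, for an effective vertical divisor $Z_j$. The sheaves
$(\cS_j/\cS_{j-1})/\cO$ are the graded pieces of a filtration of $\cT$.
Hence $\sum Z_j=Z$, and by (a) and (b)
\[
  \chi(\cT)\ \le\ \sum_j\chi\bigl(\cO(Z_j)|_{Z_j}\bigr)
   =\tfrac12\sum_j\bigl(Z_j^2-\omega\cdot Z_j\bigr)
   \ \le\ -\tfrac12\,\omega\cdot Z .
\]
On the other hand $\cQ$ surjects onto $\omega|_Z$ with kernel of finite
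length, so
\[
  \chi(\cQ)\ \ge\ \tfrac12\,(\omega\cdot Z-Z^2).
\]
Together with \eqref{E:noether} and (a), this gives the first assertion.

Next we show that $H^0(\cT)=0$. A global section of $\cS$ restricts on $C$
to a constant section of $\Omega_{K/k}\otimes\cO_C$. Near $\bar x_1$ the
sheaves $\cS$ and $\Omega_R\otimes\cO$ coincide, so the constant lies in
$\Omega_R$. Thus $H^0(\cS)=\Omega_R$. By \eqref{E:S}, the torsion module
$H^0(\cT)$ injects into $\Omega_R\otimes H^1(\cO)$, which is torsion-free by
(d).

The residue field of $R$ is infinite, so some $\alpha\in E_R$, regarded as a
section of $H$, vanishes on no component of the special fiber.
Multiplication by $\alpha$ is an injection $\cT\to\cT\otimes H$, and its
cokernel has finite length $H\cdot Z$. Therefore
\[
  h^0(\cT\otimes H)\ \le\ \omega\cdot Z-W\cdot Z
   \ \le\ \omega\cdot Z-\tfrac12Z^2-\tfrac12W^2,
\]
where the last inequality is $(W-Z)^2\le0$. The second assertion now follows
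from the first.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:criterion}]
We construct a lattice of regular one-forms and compute its determinant.

\textbf{The lattice.}
Let $z_i$ be a local equation of $\bar x_i$. Let $\widetilde\cG$ be the
sheaf of rational one-forms generated by $\Omega_{\cX/k}$ and the forms
$dz_i/z_i$. Let $\cG$ be the sheaf which equals $\Omega$ away from the
sections and equals $\sum_i\omega(\bar x_i)\subset\omega(\sum_i\bar x_i)$ on
the smooth locus.

The $\bar x_i$ are distinct prime divisors on a regular scheme. Hence a sum
$\sum f_i\,dz_i/z_i$ is a regular relative form only if $z_i$ divides $f_i$
for each $i$. It follows that, even where sections meet, residues give
isomorphisms
\[
  \widetilde\cG/\Omega_{\cX/k}\ \cong\ \cG/\Omega\ \cong\
  \bigoplus_i\cO_{\bar x_i}.
\]
So \eqref{E:cotangent} extends to an exact sequence
\[
   0\to\Omega_R\otimes\cO\to\widetilde\cG\to\cG\to0 .
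\]
Tensor it with $\omega$. The connecting homomorphism gives a map
\[
  H^0(\cG\otimes H)\to H^0(\cG\otimes\omega)\to
  \Omega_R\otimes H^1(\omega)=\Omega_R .
\]
After tensoring with $K$ this is the Kodaira--Spencer isomorphism
$H^0(\omega_C^2(\sum x_i))\to\Omega_{K/k}$. Its image $\Lambda$ is therefore
a lattice contained in $\Omega_R$, and
\begin{equation}\label{E:contained}
   \det\Lambda\subset\omega_R .
\end{equation}

\textbf{Its determinant.}
The lattice $\Lambda$ is the quotient of $H^0(\cG\otimes H)$ by its torsion
submodule, which is $H^0(\cT\otimes H)$. The module $H^1(\cG\otimes H)$ is
torsion, of some length $h\ge0$. Hence
\[
  \det\Lambda=t^{\,h^0(\cT\otimes H)-h}\,\Det(\cG\otimes H).
\]
The residue sequence, \eqref{E:TQ} and \eqref{E:vertical} give
\begin{align*}
  \Det(\cG\otimes H)&=\Det(\Omega\otimes H)\cdot\textstyle\prod_iL_{i,R},\\
  \Det(\Omega\otimes H)&=t^{e}\,\Det(\omega\otimes H),\\
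  \Det(\omega\otimes H)&=t^{\chi(\omega^2|_W)}\,\kappa_R\lambda_R .
\end{align*}
By (b), $\chi(\omega^2|_W)=\frac32\,\omega\cdot W-\frac12W^2$. Thus
$\det\Lambda=t^{c}\,\kappa_R\lambda_R\prod_iL_{i,R}$, where by
\eqref{E:noether} and Lemma~\ref{L:torsion}
\[
  c\ \le\ \bigl(\delta-\tfrac12W^2\bigr)+\delta
      +\bigl(\tfrac32\,\omega\cdot W-\tfrac12W^2\bigr)
   \ \le\ 2\delta+w .
\]
So $s\in(\det\Lambda)^{\otimes q}$, and \eqref{E:contained} finishes the
proof.
\end{proof}

The three propositions now combine as follows.

\begin{main}
Let $k$ be an algebraically closed field of any characteristic. If $g\ge3$
and $n\ge11g+12$, then the coarse moduli space $M_{g,n}$ over $k$ is of
general type.
\end{main}

\begin{proof}
Let $\xi$ and $m$ be as in Proposition~\ref{P:chow}, and put
\[
   \eta=\Delta^{gm}\,\xi\ \in\ \lambda^{(8g+4)m}.
\]
Since $\delta\ge0$, we have $\ord_R\eta\ge0$ for every $R$. Choose $q>0$
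divisible by $g(8g+4)m\mu$, and put
\[
  s=\Delta^{2q}\;\xi^{3q/(gm)}\;\eta^{b}\;P^{q/\mu},
  \qquad b=\frac{q\,(n-11g-12)}{g(8g+4)m}\ \ge 0 .
\]
This element is nonzero. The exponent of $L$ in the line containing it is
$q$, that of $\kappa$ is $-2q+3q=q$, and that of $\lambda$ is
\[
  q\Bigl(24-\frac{12(g-1)}{g}+\frac{n-11g-12}{g}-\frac ng\Bigr)=q .
\]
So $s\in\omega_K^{\otimes q}$ by \eqref{E:canonical}. By
Propositions~\ref{P:chow} and~\ref{P:det}, the forms $s$ and $rs$, for
$r\in\mathcal R$, have order at least $2q\delta+3qw$ at every divisorial
valuation ring. They are regular by Proposition~\ref{P:criterion}. Their
ratios generate $k(\mathcal R)$, over which $K$ is finite.
\end{proof}

\begin{corollary}
For $g\ge3$ and $n\ge11g+12$, the space $M_{g,n}$ is not separably uniruled
in any characteristic. In particular it is not stably rational.
\end{corollary}

\begin{proof}
Suppose that $Y\times\pp^1\dashrightarrow M_{g,n}$ is dominant, generically
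finite and separable, with $Y$ smooth. A divisorial valuation of
$k(Y\times\pp^1)$ restricts to a divisorial valuation of $K$. So $s$ pulls
back to a nonzero pluricanonical form without poles on $Y\times\pp^1$. This
is impossible, since the canonical bundle has degree $-2$ on the fibers over
$Y$. A stably rational variety of positive dimension is separably uniruled.
\end{proof}

\begin{remark}
One of the two copies of $\delta$ in Proposition~\ref{P:criterion} is the
usual one from the formula for the canonical class of the stack of stable
curves. The other pays for the torsion sheaf $\cT$, which vanishes when the
special fiber is geometrically reduced. The corollary says nothing about
inseparable parametrizations.
\end{remark}

\section*{Appendix: Noether's formula over an imperfect residue field}

Here we prove \eqref{E:noether}. For a perfect residue field the formula is
due to Deligne and Saito \cite{Sa}. Our residue fields are imperfect when
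the characteristic is positive, so we give a direct argument.

Spread $\cX/R$ out to a flat projective morphism $\cX_Y\to Y$ of smooth
varieties, where $R$ is the local ring of a smooth prime divisor
$Y_0\subset Y$ and the morphism is smooth over $Y\setminus Y_0$. Its
cotangent complex $\mathbb L$ is a two-term complex of vector bundles, as in
\eqref{E:cotangent}. The map $\mathbb L\to\omega$ induces a rational section
$\Delta'$ of $\Det(\omega)\otimes\Det(\mathbb L)^{-1}$. Both $\Delta$ and
$\Delta'$ are invertible on $Y\setminus Y_0$, and their orders along $Y_0$
are $\delta$ and $e$. The line bundles and the sections are compatible with
base change.

Choose a smooth curve $B^\circ\subset Y$ which meets $Y_0$ transversally at
a single point $y$, and let $B$ be its smooth completion. By stable
reduction, there is a finite cover $B'\to B$ of smooth projective curves,
of degree $\nu$ say, over which the generic fiber has a stable model. Over
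the complement of the preimage of $y$ take this stable model. Near the
preimage of $y$ take instead the pullback of $\cX_Y$. These glue to a flat
proper local complete intersection morphism $f:X\to B'$.

The morphism $f$ is projective. Indeed, let $A$ be the closure in $X$ of an
effective horizontal Cartier divisor which is relatively ample near the
preimage of $y$. The other singular points of $X$ have the form
$uv=\tau^j$, so $A$ is $\mathbb Q$-Cartier. For sufficiently large and
divisible $a$, the bundle $\omega_f(aA)$ is ample on every fiber.

Let $\ell$ be the class of the cotangent complex of $f$. It has rank one and
first Chern class $\omega_f$. Grothendieck--Riemann--Roch for projective
local complete intersection morphisms \cite[\S18.3]{Fu} gives
\[
  12\deg\lambda=\omega_f^2+c_2(\ell),\qquad
  \deg\det Rf_*(\omega_f-\ell)=c_2(\ell).
\]
Since $\deg\kappa=\omega_f^2$, the divisors of $\Delta$ and $\Delta'$ on
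$B'$ have the same degree. In a fiber not lying over $y$, a node
$uv=\tau^j$ contributes $j$ to both divisors. The points over $y$ contribute
$\nu\delta$ to the first and $\nu e$ to the second. Hence $\delta=e$.

\end{document}
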